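# Post-Newtonian expansions to all orders and the quadrupole formula for the Einstein–Vlasov system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every smooth, compactly supported solution of the gravitational Vlasov–Poisson system is, on any finite time interval, the limit as $c\to\infty$ of exact, asymptotically flat solutions of the Einstein–Vlasov system. These solutions have complete asymptotic expansions in powers of $1/c$ and $\log c$, both near the matter and in the wave zone. For them we prove Einstein's quadrupole formula for the emitted wave and for the loss of mass, and we derive the Burke–Thorne radiation reaction force. No symmetry or smallness is assumed of the Newtonian solution. The proof adapts Jaffe's treatment of short pulses: we solve in series on a blown-up space and remove the remaining error by a small data argument.

## 1. Introduction

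### 1.1 Background and main results

This paper concerns the gravitational radiation of an isolated, slowly moving, self-gravitating system. Einstein's quadrupole formula [8] predicts that such a system loses energy at the rate
$$\frac{G}{5c^5}\,|\dddot Q|^2,$$
where $Q$ is its Newtonian quadrupole moment.

Einstein derived this in linearized gravity, which does not describe gravitationally bound matter. Ehlers, Rosenblum, Goldberg and Havas [7] pointed out that the formula had not been deduced from the nonlinear theory. It has since been derived, with many corrections, within the *post-Newtonian expansion* in $1/c$ (see [3]). These derivations are formal. Two questions remain:

- Is the post-Newtonian expansion of an isolated system asymptotic, to all orders, to exact solutions?
- Do those solutions radiate according to the quadrupole formula?

We answer both affirmatively for collisionless matter.

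Set $G=1$. The Newtonian model is the Vlasov–Poisson system for a density $f_N(t,y,v)\ge0$:
$$Df_N=0,\qquad D:=\partial_t+v\cdot\nabla_y+\nabla U\cdot\nabla_v,\qquad U=|y|^{-1}*\int f_N\,dv. \tag{1.1}$$
Nonnegative data in $C_c^\infty(\mathbb R^6)$ launch a global smooth solution, whose support is compact on bounded time intervals [20]. Fix such a solution and a time $T>0$. After a Galilean transformation, $\int yf_N=\int vf_N=0$. Put
$$M=\int f_N,\qquad \Lambda^{ij}=\int (v^iy^j-v^jy^i)f_N,\qquad I^{ij}(t)=\int y^iy^jf_N,$$
with integrals over $(y,v)$. The first two quantities are constant. We extend $I$ from $[0,T]$, in any way, to a smooth compactly supported function on $\mathbb R$. Its values at negative times will describe waves emitted before $t=0$. Let $Q$ be the tracefree part of $I$.

For the relativistic problem, put $\varepsilon=1/c$ and measure distance in light travel time, $x=\varepsilon y$. A particle with Newtonian velocity $v$ then has tangent vector $V=(1,\varepsilon v)$ in the coordinates $(t,x)$. Let $f(t,y,v)$ be the density of rest mass with respect to $dy\,dv$. The Einstein–Vlasov system reads
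$$G^{\mu\nu}=8\pi T^{\mu\nu},\qquad \sqrt{|g|}\,T^{\mu\nu}=\int\frac{V^\mu V^\nu}{\sqrt{-g(V,V)}}\,f\,dv, \tag{1.2}$$
$$\partial_tf+v\cdot\nabla_yf+\operatorname{div}_v(\mathsf af)=0,\qquad \mathsf a^i=\varepsilon^{-1}\big(\varepsilon v^i\Gamma^0_{\alpha\beta}-\Gamma^i_{\alpha\beta}\big)V^\alpha V^\beta. \tag{1.3}$$
We describe the metric by the tensor $h$ with $\sqrt{|g|}\,g^{\mu\nu}=\mathring g^{\mu\nu}-h^{\mu\nu}$, where $\mathring g$ is the Minkowski metric. The coordinates are *harmonic* if $\partial_\nu h^{\mu\nu}=0$.

Let $r=|x|$ and $e=\partial_t$. The outgoing quadrupole wave $h_Q$ is
$$h_Q^{00}=2\partial_i\partial_j\frac{I^{ij}(t-r)}r,\qquad h_Q^{0i}=-2\partial_j\frac{\dot I^{ij}(t-r)+\Lambda^{ij}}r,\qquad h_Q^{ij}=\frac{2\ddot I^{ij}(t-r)}r. \tag{1.4}$$

**Theorem 1.1.** *For all sufficiently small $\varepsilon>0$ there is a smooth solution $(g_\varepsilon,f_\varepsilon)$ of (1.2)–(1.3) on $[0,T]\times\mathbb R^3$, in harmonic coordinates, with asymptotically flat initial data and $f_\varepsilon|_{t=0}=f_N|_{t=0}$. It has the following properties.*

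*(i) (Near zone.) On compact sets of $(t,y,v)$ there are complete asymptotic expansions*
$$f_\varepsilon\sim f_N+\sum_{j\ge2}\sum_l\varepsilon^j\log^l\!\varepsilon\; f_{jl},\qquad h_\varepsilon(t,\varepsilon y)\sim4\varepsilon^2U\,e\otimes e+\sum_{j\ge3}\sum_l\varepsilon^j\log^l\!\varepsilon\;H_{jl}(t,y).$$

*(ii) (Wave zone.) On compact subsets of $\{x\neq0\}$, $h_\varepsilon(t,x)$ has a complete expansion in the functions $\varepsilon^j\log^l\varepsilon$. It begins*
$$h_\varepsilon=\frac{4m_\varepsilon}r\,e\otimes e+\varepsilon^5h_Q+O(\varepsilon^{6-}), \tag{1.5}$$
*where $m_\varepsilon=\varepsilon^3M+O(\varepsilon^{5-})$ is a constant.*

*(iii) (Quadrupole formula.) For fixed $r\ge1$, the Hawking mass $m_H(t,r)$ of the coordinate sphere satisfies*
$$\partial_tm_H(t,r)=-\varepsilon^{10}\Big(\frac15|\dddot Q(t-r)|^2+E(t,r)\Big)+O(\varepsilon^{11-}),\qquad |E(t,r)|\le \frac Cr .$$
*Here $C$ depends only on $\Lambda$ and on finitely many derivatives of $I$ at $t-r$.*

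The sums over $l$ are finite for each $j$, and all expansions may be differentiated. In our units a mass $m$ represents the energy $c^5m/G$, so (iii) is Einstein's formula. Since $T$ is arbitrary, the radius may be taken as large as we please at any given retarded time.

To isolate the effect of radiation on the matter, we compare with a system that is surrounded by standing waves. Write $U_\varphi=|y|^{-1}*\int\varphi\,dv$, and let $\mathsf E(f)=\int\frac12(|v|^2-U_f)f$ be the Newtonian energy.

**Theorem 1.2.** *There is a second family $(\tilde g_\varepsilon,\tilde f_\varepsilon)$ as in Theorem 1.1(i)–(ii), except that $h_Q$ is replaced by the mean of (1.4) and its advanced counterpart, plus a linearized change of coordinates. It satisfies $f_\varepsilon-\tilde f_\varepsilon=\varepsilon^5\varphi+O(\varepsilon^{6-})$, where $\varphi|_{t=0}=0$ and*
$$D\varphi+\nabla(U_\varphi-\Phi)\cdot\nabla_vf_N=0,\qquad \Phi=\frac15Q^{(5)}_{ij}(t)\,y^iy^j. \tag{1.6}$$
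*Consequently*
$$\frac d{dt}\big(\mathsf E(f_\varepsilon)-\mathsf E(\tilde f_\varepsilon)\big)=-\frac{\varepsilon^5}5\Big(|\dddot Q|^2+\frac d{dt}\big(Q^{(4)}\cdot\dot Q-\dddot Q\cdot\ddot Q\big)\Big)+O(\varepsilon^{6-}).$$

The function $\Phi$ is the radiation reaction potential of Burke and Thorne [5].

**Remark 1.3.** Our solutions live on a time slab, so they do not reach null infinity. In (iii) the limit $\varepsilon\to0$ is taken before $r\to\infty$, and we make no statement about the Bondi mass. Incoming waves are excluded through the order $\varepsilon^5$ at which radiation first appears, and we impose no such condition at higher orders. We do not claim that the series converge.

### 1.2 Aspects of the proof

The strategy comes from Jaffe's thesis on Christodoulou's short pulse [11]. There a singular family of vacuum metrics is made regular by real blowup, the equations are solved in series at the boundary faces, and the series is corrected to a true solution. The correction vanishes to infinite order in the parameter. It therefore solves a small data problem, and the negative powers lost in rescaled Sobolev inequalities are harmless.

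In our problem the matter shrinks to the line $\{x=0\}$ as $\varepsilon\to0$. Blowing up this line produces two faces. At the *near face* the time derivatives of the metric drop out, and the model problem is the linearized Vlasov–Poisson system. At the *wave face* the model problem is the flat wave equation. Solving them alternately produces only mildly singular sources, so no divergent integral has to be regularized.

Two further observations are needed.

First, the series need not satisfy the gauge condition. However, the leading violation is always a smooth solution of the wave equation, and we can cancel it by adding another one.

Second, a perturbation $u$ of the metric changes the force on the particles by $\varepsilon^{-1}\partial u$. A direct energy estimate would allow exponential growth in $1/\varepsilon$, which no power of $\varepsilon$ could absorb. The continuity equation shows that the dangerous term is a time derivative up to admissible errors. We include it in the energy.

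### 1.3 Related work

The formal theory is extensive. The treatment of gravitational stresses as part of the source is due to Landau and Lifshitz [12], and matched asymptotic expansions were applied to the problem by Burke [5]. The all-order structure, including logarithms, was worked out by Blanchet and Damour [4] and by Poujade and Blanchet [21]. Rendall [22] showed that a naive expansion in powers, with asymptotically flat coefficients, breaks down after finitely many orders. Futamase and Schutz [9] and Winicour [25] argued for the asymptotic validity of the expansion and of the quadrupole formula from the initial value problem, without existence proofs.

On the rigorous side, Rendall [23] established the Newtonian limit of the Einstein–Vlasov system. Oliynyk did so for perfect fluids [16] and obtained the first post-Newtonian correction [17]. On a torus, where there is no wave zone, he obtained expansions to every order [18]. Bauer, Kunze, Rein and Rendall [1] studied multipole radiation for Vlasov matter coupled to electromagnetism or to scalar gravity. To our knowledge, for an isolated system in general relativity no expansion has previously been justified up to the order at which radiation appears.

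Our blown-up space, and alternation between its two faces, also occur in Hintz's gluing of a small black hole along a geodesic [10]. The form of the constraints in Section 5.1 is Lottermoser's [13]. Our use of the continuity equation is related to the subtraction of the Newtonian potential in [16].

### 1.4 Notation

Greek indices run from $0$ to $3$, and Latin indices from $1$ to $3$. The symbol $\partial$ stands for derivatives in $(t,x)$, and $\partial_y=\varepsilon\partial_x$. We write $\Box=-\partial_t^2+\Delta_x$ and $\omega=x/r$.

The notation $O(\varepsilon^{n-})$ means $O(\varepsilon^{n-\delta})$ for every $\delta>0$, and $O(\varepsilon^\infty)$ means $O(\varepsilon^N)$ for every $N$. Constants may depend on $f_N$, $T$, the extension of $I$ and the number of derivatives taken, but not on $\varepsilon$.

We fix a radial cutoff $\psi$, supported in the unit ball and equal to $1$ near the origin. A function is in $S^{-d}$ if $|\partial^\alpha u|\lesssim r^{-d-|\alpha|}$ for $r\ge1$, $t\in[0,T]$ and all $\alpha$. Note that $\alpha$ includes time derivatives.

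### 1.5 Outline of the paper

Section 2 introduces the blown-up space and the two model problems. Section 3 constructs solutions in formal series, and Section 4 computes their radiative terms. Section 5 corrects them to exact solutions. Section 6 proves the formula for the loss of mass.

## 2. The reduced equations and the blown-up space

### 2.1 The equations in wave gauge

Put $\mathfrak g=\mathring g^{-1}-h$ and $\Upsilon^\mu=\partial_\nu h^{\mu\nu}$. The Landau–Lifshitz form of the Einstein tensor [12, §96] gives
$$2|g|G^{\mu\nu}=-\mathfrak g^{\alpha\beta}\partial_\alpha\partial_\beta h^{\mu\nu}-B^{\mu\nu}(h)(\partial h,\partial h)+\mathfrak g^{\mu\alpha}\partial_\alpha\Upsilon^\nu+\mathfrak g^{\nu\alpha}\partial_\alpha\Upsilon^\mu-\mathfrak g^{\mu\nu}\partial_\alpha\Upsilon^\alpha, \tag{2.1}$$
where $B(h)$ is a quadratic form depending smoothly on small $h$. Define
$$\mathcal E(h,f)=\mathfrak g^{\alpha\beta}\partial_\alpha\partial_\beta h+B(h)(\partial h,\partial h)+16\pi|g|T,$$
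and let $\mathcal V(h,f)$ be the left side of the Vlasov equation (1.3). If $\mathcal E$, $\mathcal V$ and $\Upsilon$ vanish, then (1.2)–(1.3) hold.

We will use the following structure of the matter terms:
$$|g|T^{\mu\nu}=\int V^\mu V^\nu\,\varpi(h,\varepsilon v)f\,dv,\qquad \mathsf a=\varepsilon^{-1}A(h,\varepsilon v)\partial h. \tag{2.2}$$
Here $\varpi$ and $A$ are smooth near $(0,0)$, and
$$\varpi=1+O(|h|+|\varepsilon v|^2),\qquad (A(0,0)\partial h)^i=\tfrac14\partial_i(h^{00}+h^{jj})+\partial_th^{0i}.$$

**Lemma 2.1.** *For any $(h,f)$,*
$$\mathfrak g^{\alpha\beta}\partial_\alpha\partial_\beta\Upsilon+B'(h)(\partial h,\partial\Upsilon)=Z, \tag{2.3}$$
*where $B'(h)$ is bilinear and $Z$ is linear in $\mathcal E$, $\partial\mathcal E$ and a velocity integral of $\mathcal V$. The coefficients are smooth in $h$, $\partial h$ and $\varepsilon v$.*

*Proof.* Integration by parts in $v$ and the geodesic equation give
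$$\sqrt{|g|}\,\nabla_\nu T^{\mu\nu}=\int V^\mu(-g(V,V))^{-1/2}\,\mathcal V\,dv.$$
Divide (2.1) by $|g|$, take the covariant divergence and use the contracted Bianchi identity. The second derivatives of $\partial_\alpha\Upsilon^\alpha$ type cancel, leaving (2.3). ∎

### 2.2 The blown-up space

Let $\mathcal M$ be the real blowup of $[0,T]_t\times\mathbb R^3_x\times[0,1)_\varepsilon$ at $\{x=0,\ \varepsilon=0\}$. Put $\rho=(\varepsilon^2+r^2)^{1/2}$. The near face $\mathbf{nf}$ has defining function $\rho$ and interior coordinates $(t,y)$. The wave face $\mathbf{wf}$ has defining function $\varepsilon/\rho$ and interior coordinates $(t,x)$.

Following [11], we call a function *log-smooth* if it is polyhomogeneous with integer exponents and finitely many powers of the logarithm at each exponent. We allow logarithms in the leading term.

**Definition 2.2.** The space $\mathcal A^{p,q}$ consists of the log-smooth functions on $\mathcal M$ whose exponents are at least $p$ at $\mathbf{nf}$ and at least $q$ at $\mathbf{wf}$, and whose expansion at $\mathbf{wf}$ holds in $S^{-3/4}$ on $\{r\ge1\}$.

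The space $\mathcal F^p$ consists of the functions of $(t,y,v,\varepsilon)$ that are supported in $\operatorname{supp}f_N$ and are log-smooth in $\varepsilon$ with exponents at least $p$.

Up to logarithms, an element of $\mathcal A^{p,q}$ has size $\varepsilon^q\rho^{p-q}$ on $\{r\le1\}$. We recall the standard properties of these spaces ([14], [11, Appendix B]).

**(A)** Orders add under multiplication. Multiplication by a smooth function of an element of $\mathcal A^{2,3}$ preserves each space. Moreover
$$\partial_x:\mathcal A^{p,q}\to\rho^{-1}\mathcal A^{p,q},\qquad \partial_t:\mathcal A^{p,q}\to\rho^{-1}\mathcal A^{p+1,q}.$$

**(B)** Every $u\in\mathcal A^{p,q}$ has a leading part at each face:
$$u\equiv\psi(x)\,\varepsilon^p\sum_l\log^l\!\varepsilon\;u_l(t,y)\mod\mathcal A^{p+1,q},$$
$$u\equiv(1-\psi(y))\,\varepsilon^q\sum_l\log^l\!\varepsilon\;u'_l(t,x)\mod\mathcal A^{p,q+1}.$$
The $u_l$ are smooth, and log-smooth of order $|y|^{p-q}$ at infinity. The $u'_l$ are in $S^{-3/4}$, and log-smooth of order $r^{p-q}$ at $x=0$. Conversely, all such expressions belong to $\mathcal A^{p,q}$. The analogous statements hold for $\rho^{-k}\mathcal A^{p,q}$.

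**(C)** (Borel's lemma.) A series whose terms have orders tending to infinity has an asymptotic sum. The sum is obtained by cutting off each term in $\varepsilon$.

### 2.3 The model problems

For integer $j$ and a function $\phi$ on the sphere,
$$\Delta\big(r^j\log^l\! r\;\phi\big)=r^{j-2}\Big[\log^l\! r\;\big(j(j+1)+\Delta_{S^2}\big)\phi+l(2j+1)\log^{l-1}\!r\;\phi+l(l-1)\log^{l-2}\!r\;\phi\Big].$$
The operator $j(j+1)+\Delta_{S^2}$ is elliptic and self-adjoint, and $2j+1\neq0$. Hence every term $r^{j-2}\log^l r\,\phi$ is the Laplacian of a finite sum of terms of order $r^j$. A component of $\phi$ in the kernel costs one more logarithm. We use this at both faces.

**Lemma 2.3.** *Let $F(t,y)$ be a smooth symmetric tensor which is log-smooth of order $|y|^{-3}$. Let $G(t,y,v)$ be smooth and supported in $\operatorname{supp}f_N$. Then there are smooth $H$ and $\varphi$ such that*
$$\Delta_yH+16\pi\Big(\int\varphi\,dv\Big)e\otimes e=F,\qquad D\varphi+\tfrac14\nabla(H^{00}+H^{jj})\cdot\nabla_vf_N=G.$$
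*Here $H$ is log-smooth of order $|y|^{-1}$, and $\varphi$ is supported in $\operatorname{supp}f_N$ and vanishes at $t=0$. If $F=0$, we may take $H=4U_\varphi\,e\otimes e$.*

*Proof.* Solve $\Delta H_*=F$ in series at infinity and take an asymptotic sum. The error is rapidly decreasing. Its Newtonian potential has a multipole expansion, and subtracting it gives an exact solution $H_*$ of order $|y|^{-1}$.

Set $H=H_*+4U_\varphi\,e\otimes e$. It remains to solve $D\varphi+\nabla U_\varphi\cdot\nabla_vf_N=G'$, with $G'$ smooth and supported in $\operatorname{supp}f_N$. This support is invariant under the flow of $D$. On functions supported there, $\varphi\mapsto\nabla U_\varphi\cdot\nabla_vf_N$ is bounded in every $H^k$. Picard iteration along the flow therefore converges on $[0,T]$ to a smooth solution. ∎

We call a smooth symmetric tensor $w\in S^{-3/4}$ with $\Box w=0$ a *free wave*.

**Lemma 2.4.**

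*(i) Let $F\in S^{-11/4}$ be smooth for $x\neq0$ and log-smooth of order $r^{-2}$ at $x=0$. Then $\Box u=F$ has a solution on $\{x\neq0\}$ which is in $S^{-3/4}$ and is log-smooth of order $r^0$.*

*(ii) Let $Y\in S^{-7/4}$ be a smooth vector field with $\Box Y=0$. Then there is a free wave $w$ with $\partial_\nu w^{\mu\nu}=-Y^\mu$.*

*(iii) If $\Box w=0$ and all time derivatives of $w$ are bounded in $H^{-s}_{\rm loc}(\mathbb R^3)$ for a fixed $s$, then $w$ is smooth.*

*Proof.* (i) At $x=0$ the term $\partial_t^2$ is of lower order than $\Delta$. We can thus solve in series there and take a compactly supported asymptotic sum. The error vanishes to infinite order at $x=0$, so it is smooth.

Solve away the error with zero Cauchy data. Kirchhoff's formula bounds $\partial_x^\alpha$ of the solution and of its first time derivative by $r^{-11/4-|\alpha|}$. The equation then gives the required bounds on higher time derivatives.

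(ii) For a scalar solution $Y\in S^{-7/4}$, let $\phi\in S^{-3/4}$ be the decaying solution of $\Delta\phi=-\partial_tY|_{t=0}$. Put $\mathsf IY=\phi-\int_0^tY\,dt'$. Then $\mathsf IY\in S^{-3/4}$, $\Box\,\mathsf IY=0$ and $\partial_t\mathsf IY=-Y$. Take
$$w^{ij}=0,\qquad w^{0i}=\mathsf IY^i,\qquad w^{00}=\mathsf I(Y^0+\partial_iw^{0i}).$$

(iii) Apply elliptic regularity repeatedly to $\Delta\partial_t^kw=\partial_t^{k+2}w$. ∎

## 3. Solving in formal series

### 3.1 Setup and statements

Let $U^i=|y|^{-1}*\int v^if_N\,dv$. Our starting point is the tensor $h_N$ given by
$$h_N^{00}=4\varepsilon^2\Big(\psi(x)U+(1-\psi(x))\frac M{|y|}\Big),\qquad h_N^{0i}=4\varepsilon^3\psi(x)U^i,\qquad h_N^{ij}=0.$$
Because the centre of mass and the total momentum vanish,
$$U-M/|y|=O(|y|^{-3}),\qquad U^i=O(|y|^{-2}). \tag{3.1}$$
Both sides have multipole expansions, so $h_N\in\mathcal A^{2,3}$.

**Definition 3.1.** A pair $(h,f)$ is *admissible* if $h-h_N\in\mathcal A^{4,5}$, $f-f_N\in\mathcal F^2$ and $f=f_N$ at $t=0$. Its *errors have order $(p,q)$* if
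$$\mathcal E\in\rho^{-2}\mathcal A^{p,q},\qquad \mathcal V\in\mathcal F^{p-2}.$$
It is a *reduced formal solution* if this holds for all $p$ and $q$. It is a *formal solution* if, in addition, $\Upsilon\in\rho^{-1}\mathcal A^{p,q}$ for all $p$ and $q$.

The construction rests on two propositions.

**Proposition 3.2.** *Let $(h,f)$ be admissible with errors of order $(p,q)$, where $q\in\{p,p+1\}$ and $q\ge5$. Then there are $\delta h\in\mathcal A^{p,q}$ and $\delta f\in\mathcal F^{p-2}$ such that $(h+\delta h,f+\delta f)$ is a reduced formal solution.*

**Proposition 3.3.** *Let $(h,f)$ be a reduced formal solution with $\Upsilon\in\rho^{-1}\mathcal A^{p,q}$ for some $p$ and some $q\ge5$. Then there are $\delta h\in\mathcal A^{q,q}$ and $\delta f\in\mathcal F^{q-1}$ such that $(h+\delta h,f+\delta f)$ is a formal solution.*

They apply to $(h_N,f_N)$ by the next lemma. Hence formal solutions exist.

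**Lemma 3.4.** *The errors of $(h_N,f_N)$ have order $(4,5)$, and $\Upsilon\in\rho^{-1}\mathcal A^{4,5}$.*

*Proof.* Where $\psi(x)=1$, the spatial Laplacian of $h_N$ cancels the leading terms of $16\pi|g|T^{0\mu}$. The rest of $|g|T$ is $O(\varepsilon^2)$ and has compact support in $y$.

By (3.1), $\partial_t^2h_N$ lies in $\rho^{-2}\mathcal A^{4,5}$, and so do the terms containing derivatives of $\psi$. The nonlinear terms lie in $\rho^{-2}\mathcal A^{4,6}$ by (A). The claim about $\Upsilon$ also follows from (3.1).

Finally, (2.2) gives $\mathsf a=\nabla U+O(\varepsilon^2)$ on the support of $f_N$. Therefore $\mathcal V\in\mathcal F^2$. ∎

### 3.2 The higher-order terms

We first record how the errors respond to a correction.

**Lemma 3.5.** *Let $(h,f)$ be admissible, and let $\delta h\in\mathcal A^{p,q}$ and $\delta f\in\mathcal F^{p-2}$, with $p\ge4$ and $q\ge5$. Adding $(\delta h,\delta f)$ changes $\mathcal E$ by*
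$$\Box\,\delta h+16\pi\Big(\int\delta f\,dv\Big)e\otimes e\mod\rho^{-2}\mathcal A^{p+1,q+3},$$
*and it changes $\mathcal V$ by*
$$D\,\delta f+\tfrac14\varepsilon^{-2}\,\nabla_y(\delta h^{00}+\delta h^{jj})\cdot\nabla_vf_N\mod\mathcal F^{p-1}.$$

*Proof.* Consider the vacuum terms in the change of $\mathcal E$, other than $\Box\,\delta h$. Each contains two derivatives, a factor $\delta h$ and a further factor from $\mathcal A^{2,3}$. They therefore lie in $\rho^{-2}\mathcal A^{p+2,q+3}$. The omitted matter terms are $O(\varepsilon^{(p-1)-})$ by (2.2) and have compact support in $y$.

On $\operatorname{supp}f_N$, the acceleration changes by $\frac14\varepsilon^{-2}\nabla_y(\delta h^{00}+\delta h^{jj})+O(\varepsilon^{(p-1)-})$. Indeed, a time derivative, a factor $\varepsilon v$ or a further factor $h$ each gains at least one power of $\varepsilon$. Since $\mathsf a-\nabla U$ and $f-f_N$ are $O(\varepsilon^{2-})$ and $p\ge4$, the second formula follows. ∎

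*Proof of Proposition 3.2.* We improve the errors in the order $(p,p)\to(p,p+1)\to(p+1,p+1)$.

Suppose first that $q=p$. By (B), the leading part of $\mathcal E$ at $\mathbf{wf}$ is $\varepsilon^p\sum_l\log^l\varepsilon\,F_l(t,x)$, where each $F_l$ is as in Lemma 2.4(i). Solve $\Box u_l=-F_l$ and set
$$\delta h=(1-\psi(y))\,\varepsilon^p\sum_l\log^l\!\varepsilon\;u_l\in\mathcal A^{p,p},\qquad \delta f=0.$$
By Lemma 3.5, the new errors have order $(p,p+1)$.

Suppose now that $q=p+1$. The leading parts of $\mathcal E$ at $\mathbf{nf}$ and of $\mathcal V$ are
$$\varepsilon^{p-2}\sum_l\log^l\!\varepsilon\;F_l(t,y)\qquad\text{and}\qquad\varepsilon^{p-2}\sum_l\log^l\!\varepsilon\;G_l,$$
where $F_l$ has order $|y|^{-3}$. Apply Lemma 2.3 to $(-F_l,-G_l)$ and set
$$\delta h=\psi(x)\,\varepsilon^p\sum_l\log^l\!\varepsilon\;H_l\in\mathcal A^{p,p+1},\qquad \delta f=\varepsilon^{p-2}\sum_l\log^l\!\varepsilon\;\varphi_l. \tag{3.2}$$
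The term $\partial_t^2\delta h$ and the terms containing derivatives of $\psi$ lie in $\rho^{-2}\mathcal A^{p+1,p+1}$. By Lemma 3.5, the new errors have order $(p+1,p+1)$.

Both steps preserve admissibility. Iterate them and sum the corrections using (C). Comparing with the partial sums by Lemma 3.5 shows that the errors of the sum have every order. ∎

### 3.3 The gauge condition

**Lemma 3.6.** *Let $(h,f)$ be a reduced formal solution, and let $w=\varepsilon^q\sum_l\log^l\varepsilon\,w_l$, where the $w_l$ are free waves and $q\ge5$. Then there is a reduced formal solution that agrees with $(h+w,f)$ modulo $\mathcal A^{q+1,q+2}\times\mathcal F^{q-1}$.*

*Proof.* We have $w\in\mathcal A^{q,q}$ and $\Box w=0$. Since the $w_l$ are smooth in $x$, we also have $\nabla_yw=O(\varepsilon^{(q+1)-})$ for bounded $y$. By Lemma 3.5, the errors of $(h+w,f)$ have order $(q+1,q+2)$. Apply Proposition 3.2. ∎

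*Proof of Proposition 3.3.* The right side of (2.3) vanishes to infinite order.

Suppose that $p\le q$. The leading coefficients of $\Upsilon$ at $\mathbf{nf}$ have order $|y|^{p-1-q}$, so they decay at infinity. By (2.3) they are harmonic in $y$, and hence they vanish. Repeating this argument gives $\Upsilon\in\rho^{-1}\mathcal A^{q+1,q}$.

The leading part of $\Upsilon$ at $\mathbf{wf}$ is therefore $\varepsilon^q\sum_l\log^l\varepsilon\,Y_l(t,x)$, where $Y_l\in S^{-7/4}$ is log-smooth of order $r^0$. By (2.3), $\Box Y_l=0$ for $x\ne0$. Since $\partial Y_l=O(r^{-1}|\log r|^k)$ for some $k$, this equation holds across $x=0$ in the sense of distributions. By Lemma 2.4(iii), $Y_l$ is smooth.

Choose free waves $w_l$ with divergence $-Y_l$, using Lemma 2.4(ii), and apply Lemma 3.6. We obtain a reduced formal solution with $\Upsilon\in\rho^{-1}\mathcal A^{q+1,q+1}$. It differs from $(h,f)$ by an element of $\mathcal A^{q,q}\times\mathcal F^{q-1}$. Iterate in $q$ and use (C). ∎

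## 4. The radiative terms

### 4.1 The behaviour at $\mathbf{wf}$ through order $\varepsilon^5$

**Proposition 4.1.** *There is a formal solution whose expansion at $\mathbf{wf}$ begins as in (1.5).*

We will show that every formal solution has this expansion up to a free wave of order $\varepsilon^5$. The amplitude of the outgoing wave is thus forced by the equations.

*Proof.* Take any formal solution and put $\tau=-\Box h/16\pi$. Then
$$\partial_\nu\tau^{\mu\nu}=O(\varepsilon^\infty),\qquad \tau=|g|T+N+O(\varepsilon^\infty),$$
where $N\in\rho^{-2}\mathcal A^{4,6}$ collects the nonlinear vacuum terms. We expand $\tau$ as a distribution in $x$, depending smoothly on $t$. Below, $\delta$ is the Dirac mass at $x=0$.

For a compactly supported function $\phi(y)$, Taylor expansion of the test function gives
$$\phi(x/\varepsilon)=\varepsilon^3\Big[\Big(\int\phi\Big)\delta-\varepsilon\Big(\int\phi\,y^i\Big)\partial_i\delta+\frac{\varepsilon^2}2\Big(\int\phi\,y^iy^j\Big)\partial_i\partial_j\delta+O(\varepsilon^3)\Big].$$
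This applies to $|g|T$.

The leading part of $N$ at $\mathbf{nf}$ is $\varepsilon^2$ times terms of order $|y|^{-4}$. These are integrable in $y$, and contribute multiples of $\varepsilon^5\delta$ with error $O(\varepsilon^{6-})$. The remainder of $N$ is bounded by $\varepsilon^6\rho^{-3}$ up to logarithms, so it is $O(\varepsilon^{6-})$ in $L^1_{\rm loc}$.

Put $J^{ij}=\int v^iy^jf_N=\frac12(\dot I^{ij}+\Lambda^{ij})$. Modulo $O(\varepsilon^{6-})$, we conclude that
$$\tau^{00}=(\varepsilon^3M+\varepsilon^5S^{00})\delta+\tfrac12\varepsilon^5I^{ij}\partial_i\partial_j\delta,\qquad \tau^{0i}=\varepsilon^5\big(S^{0i}\delta-J^{ij}\partial_j\delta\big),\qquad \tau^{ij}=\varepsilon^5S^{ij}\delta.$$
Here $S^{\mu\nu}$ is symmetric, smooth in $t$ and polynomial in $\log\varepsilon$. It includes the gravitational stresses, which we need not compute. The conservation law gives
$$\dot S^{00}=0,\qquad S^{0i}=0,\qquad S^{ij}=\dot J^{ij}=\tfrac12\ddot I^{ij}.$$

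Let $m_\varepsilon=\varepsilon^3M+\varepsilon^5S^{00}$ and $h_*=4m_\varepsilon r^{-1}e\otimes e+\varepsilon^5h_Q$. Recall that $\Box(a(t-r)/r)=-4\pi a(t)\delta$ for any function $a$. Hence, as distributions,
$$\Box(h-h_*)=O(\varepsilon^{6-}),\qquad \partial_\nu(h-h_*)^{\mu\nu}=O(\varepsilon^\infty).$$

The tensor $h$ itself has a distributional expansion modulo $O(\varepsilon^{6-})$. Near $x=0$, $h_N$ is a convolution with $1/r$ of functions of the form $\phi(x/\varepsilon)$. The difference $h-h_N\in\mathcal A^{4,5}$ has locally integrable leading coefficients at $\mathbf{wf}$, and the remainder is $O(\varepsilon^{6-})$ in $L^1_{\rm loc}$. Thus
$$h-h_*=\varepsilon^5\sum_l\log^l\!\varepsilon\;w_l+O(\varepsilon^{6-}),$$
where $\Box w_l=0$ and $\partial_\nu w_l^{\mu\nu}=0$ across $x=0$. By Lemma 2.4(iii), the $w_l$ are smooth. They lie in $S^{-3/4}$ because $I$ has compact support, so they are free waves.

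Subtract them using Lemma 3.6. As they are divergence free, the resulting reduced formal solution has $\Upsilon\in\rho^{-1}\mathcal A^{6,7}$. Proposition 3.3 turns it into a formal solution without changing the terms at $\mathbf{wf}$ through order $\varepsilon^5$. ∎

### 4.2 Radiation reaction

**Proposition 4.2.** *Let $(h,f)$ be as in Proposition 4.1. There is a formal solution $(\tilde h,\tilde f)$ whose term of order $\varepsilon^5$ at $\mathbf{wf}$ is as described in Theorem 1.2. It satisfies $f-\tilde f\equiv\varepsilon^5\varphi$ modulo $\mathcal F^6$, where $\varphi$ is given by (1.6).*

*Proof.* For a smooth function $a(t)$, put
$$\{a\}=\frac{a(t-r)-a(t+r)}{2r}=-\dot a-\frac{r^2}6\dddot a-\frac{r^4}{120}a^{(5)}+O(r^6).$$
This is a smooth solution of the wave equation. Half the difference between (1.4) and its advanced counterpart is the free wave
$$w^{00}=2\partial_i\partial_j\{I^{ij}\},\qquad w^{0i}=-2\partial_j\{\dot I^{ij}\},\qquad w^{ij}=2\{\ddot I^{ij}\}.$$

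We simplify $w$ by a linearized change of coordinates. This is the classical passage to the Burke–Thorne gauge (cf. [2]). Such a change adds $\partial^\mu\xi^\nu+\partial^\nu\xi^\mu-\mathring g^{\mu\nu}\partial_\alpha\xi^\alpha$, and it preserves the divergence condition when $\Box\xi=0$. The choice $\xi^0=\frac23\{\operatorname{tr}\dot I\}$, $\xi^i=0$ removes the trace of $I$.

Next, let $Q^{(-1)}$ be a primitive of $Q$ and put
$$\Theta=\partial_i\partial_j\{Q^{(-1)}_{ij}\}=-\tfrac1{15}Q^{(4)}_{ij}x^ix^j+O(r^4),\qquad \Xi_i=\partial_j\{Q_{ij}\}=-\tfrac13\dddot Q_{ij}x^j+O(r^3).$$
Note that $\partial_i\Xi_i=\dot\Theta$. The further change $\xi^0=-\frac52\Theta$, $\xi^i=-3\Xi_i$ produces the divergence-free free wave
$$\hat w^{00}=\tfrac32\dot\Theta,\qquad \hat w^{0i}=\dot\Xi_i-\tfrac52\partial_i\Theta,\qquad \hat w^{ij}=2\{\ddot Q_{ij}\}-3(\partial_i\Xi_j+\partial_j\Xi_i)+\tfrac{11}2\delta_{ij}\dot\Theta.$$
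The expansions above show that $\hat w=O(r^2)$ and that
$$\tfrac14(\hat w^{00}+\hat w^{jj})=3\dot\Theta=-\tfrac15Q^{(5)}_{ij}x^ix^j+O(r^4).$$

In particular $\varepsilon^5\hat w\in\mathcal A^{7,5}$. By Lemma 3.5, the pair $(h-\varepsilon^5\hat w,f)$ satisfies
$$\mathcal E\in\rho^{-2}\mathcal A^{8,8},\qquad \mathcal V\equiv\varepsilon^5\nabla\Phi\cdot\nabla_vf_N\mod\mathcal F^6.$$
Apply Proposition 3.2 with $(p,q)=(7,8)$. In its first step (3.2) we have $F=0$, so that step adds $-\varepsilon^5\varphi$ to $f$. All later steps change $f$ by elements of $\mathcal F^6$.

The result has $\Upsilon\in\rho^{-1}\mathcal A^{7,8}$. Proposition 3.3 now gives a formal solution, at the cost of a further change in $\mathcal A^{8,8}\times\mathcal F^7$. Its wave of order $\varepsilon^5$ is $h_Q-\hat w$, as required. ∎

## 5. Obtaining an exact solution

**Theorem 5.1.** *Let $(h,f)$ be a formal solution. For small $\varepsilon$ there is a smooth solution $(h+u,f+\varphi)$ of (1.2)–(1.3) on $[0,T]\times\mathbb R^3$, in harmonic coordinates, with $\varphi|_{t=0}=0$. The functions $u$ and $\varphi$, and all their derivatives, are uniformly $O(\varepsilon^\infty)$. At $t=0$ we have $h+u=O(r^{-3/4})$ and $\partial(h+u)=O(r^{-7/4})$, with corresponding bounds on spatial derivatives.*

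Admissibility gives the global bounds
$$|\partial^\alpha h|\lesssim\varepsilon^2\rho^{-|\alpha|}. \tag{5.1}$$
It also shows that $f$ is bounded with all $(t,y,v)$ derivatives and has fixed compact support in $(y,v)$. These facts and the smallness of the errors are all that we use. We write $h'=h+u$ and $f'=f+\varphi$.

### 5.1 The constraints

**Lemma 5.2.** *There are Cauchy data for $h'$, with $f'=f$ at $t=0$, for which any solution of $\mathcal E=0$ has $\Upsilon=\partial_t\Upsilon=0$ at $t=0$. They satisfy*
$$|\partial_x^\alpha u|+\rho\,|\partial_x^\alpha\partial_tu|\lesssim\varepsilon^N\rho^{-3/4-|\alpha|}$$
*for all $\alpha$ and $N$.*

*Proof.* At $t=0$, keep $h^{ij}$ and $\partial_th^{ij}$ unchanged and put $h'^{0\mu}=h^{0\mu}+z^\mu$. Define the remaining first derivatives, and provisional second derivatives, by the gauge condition:
$$\partial_th'^{0\mu}=-\partial_jh'^{j\mu},\qquad \partial_t^2h'^{0\mu}=-\partial_j\partial_th'^{j\mu}. \tag{5.2}$$
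The provisional second derivatives do not depend on $z$.

The only second time derivative in $\mathcal E^{0\mu}$ is $\partial_t^2h'^{0\mu}$. Substituting (5.2) therefore turns $\mathcal E^{0\mu}=0$ into an equation
$$\Delta z=R_0+R(z),\qquad R(0)=0.$$
Since $(h,f)$ is a formal solution, $|\partial_x^\alpha R_0|\lesssim\varepsilon^N\rho^{-11/4-|\alpha|}$.

Use Hölder norms in which each derivative is weighted by $\rho$. Give $z$ the weight $\rho^{-3/4}$ and the right side the weight $\rho^{-11/4}$. After scaling to the variable $y$, these are the usual weighted Hölder spaces on $\mathbb R^3$. The Laplacian is an isomorphism between them because $0<3/4<1$, and the norm of its inverse does not depend on $\varepsilon$.

By (5.1) and the bound $\rho^2|f|\lesssim\varepsilon^2$, the Lipschitz constant of $R$ on a small ball is $O(\varepsilon^2+\varepsilon^{-3/4}\|z\|)$. The contraction principle gives a solution $z=O(\varepsilon^\infty)$. Elliptic estimates give the same bound for all derivatives.

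The data satisfy $\Upsilon=0$ by (5.2). The equation $\mathcal E^{0\mu}=0$ determines $\partial_t^2h'^{0\mu}$ uniquely, so this derivative equals its provisional value. Thus $\partial_t\Upsilon=0$ as well. ∎

### 5.2 Energy estimates

For $k\ge10$, define
$$W^2=\sum_{|\alpha|\le k}\|\partial_y^\alpha\partial u\|^2_{L^2(dx)}+\varepsilon^2\sum_{|\alpha|+|\beta|\le k}\|\partial_y^\alpha\partial_v^\beta\varphi\|^2_{L^2(dx\,dv)}.$$
The data of Lemma 5.2 have $W(0)=O(\varepsilon^\infty)$.

**Proposition 5.3.** *Let $\varepsilon$ be small. Suppose that $(h',f')$ solves $\mathcal E=\mathcal V=0$ with these data on a subinterval $[0,T']$ of $[0,T]$, and that $W\le\varepsilon^{10}$ there. Then $W\le C_{k,N}\,\varepsilon^N$ on $[0,T']$ for every $N$, with constants independent of $T'$.*

*Proof.* **Preliminaries.** The Sobolev inequality in the variable $y$ loses a factor $\varepsilon^{-3/2}$. Hence the following quantities are $O(\varepsilon^7)$ in the supremum norm:

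- $u$ itself;
- $\partial_y^\alpha\partial u$ for $|\alpha|\le k-2$;
- the $(y,v)$ derivatives of $\varphi$ of order at most $k-4$.

In particular the acceleration $\mathsf a'$ is bounded, so $f'$ stays in a fixed compact set of $(y,v)$. On this set $\rho\lesssim\varepsilon$. We will repeatedly use Hardy's inequality $\|u/\rho\|_{L^2}\le2\|\nabla_xu\|_{L^2}$.

**The equations.** Put $\sigma=\int\varphi\,dv$ and $j=\int v\varphi\,dv$. Subtract the equations for $(h,f)$ from those for $(h',f')$, and divide the wave equation by $-\mathfrak g'^{00}$. This gives
$$Pu=-16\pi\sigma\,e\otimes e+R_1,\qquad P=-\partial_t^2+2b^i\partial_i\partial_t+c^{ij}\partial_i\partial_j, \tag{5.3}$$
$$\partial_t\varphi+v\cdot\nabla_y\varphi+\operatorname{div}_v(\mathsf a'\varphi)=-\operatorname{div}_v\big((\mathsf a'-\mathsf a)f\big)-\mathcal V(h,f). \tag{5.4}$$
Here $b^i$ and $c^{ij}-\delta^{ij}$ are smooth functions of $h'$ that vanish at $h'=0$. By (2.2) and (5.1), $R_1$ consists of:

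- the error $\mathcal E(h,f)$, times a bounded factor;
- terms linear in $\partial u$, with bounded coefficients;
- terms linear in $u$, with coefficients $O(\rho^{-1})$;
- velocity integrals of $\varphi$, with coefficients $O(\varepsilon)$;
- terms of the same kinds, or products $u\varphi$ and $\partial u\,\partial u$, with further factors of $u$.

These coefficient bounds persist after applying $\partial_y$.

Apply $\partial_y^\alpha$, $|\alpha|\le k$, to (5.3), and denote the result by a subscript $\alpha$. In $[P,\partial_y^\alpha]u$, one derivative $\partial_x=\varepsilon^{-1}\partial_y$ is paired with a differentiated coefficient. The part of that coefficient coming from $h$ is $O(\varepsilon^2)$.

In each nonlinear term, all factors but one are controlled in the supremum norm by the preliminary bounds. These bounds absorb the factors $\varepsilon^{-1}$. Therefore
$$\|Pu_\alpha+16\pi\sigma_\alpha\,e\otimes e\|_{L^2}\lesssim W+\varepsilon^N. \tag{5.5}$$

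By (2.2), the right side of (5.4) has $H^k$ norm $O(\varepsilon^{-1}W+\varepsilon^N)$. Here the $H^k$ norm is the one appearing in $W$. The field $\mathsf a$ is bounded with all $(y,v)$ derivatives, and the commutator terms containing $\mathsf a'-\mathsf a$ are estimated as above. The usual transport estimate gives
$$\frac d{dt}\,\varepsilon^2\|\varphi\|_{H^k}^2\lesssim W^2+\varepsilon^NW. \tag{5.6}$$

**The modified energy.** Let $\mathsf e_\alpha=\frac12\int(|\partial_tu_\alpha|^2+c^{ij}\partial_iu_\alpha\cdot\partial_ju_\alpha)\,dx$. The first derivatives of $b$ and $c$ are bounded, so (5.5) gives
$$\frac d{dt}\mathsf e_\alpha=16\pi\int\partial_tu_\alpha^{00}\,\sigma_\alpha\,dx+O(W^2+\varepsilon^NW).$$
Estimated directly, the integral is only $O(\varepsilon^{-1}W^2)$. However, integrating (5.4) in $v$ removes every force term and leaves
$$\partial_t\sigma=-\varepsilon\operatorname{div}_xj+O(\varepsilon^\infty).$$
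Hence
$$\int\partial_tu_\alpha^{00}\,\sigma_\alpha\,dx=\frac d{dt}\int u_\alpha^{00}\sigma_\alpha\,dx-\varepsilon\int\nabla_xu_\alpha^{00}\cdot j_\alpha\,dx+O(\varepsilon^NW).$$
The middle term is $O(W^2)$.

Since $\rho\lesssim\varepsilon$ on the support of $\sigma$, Hardy's inequality gives
$$\Big|\int u_\alpha^{00}\sigma_\alpha\,dx\Big|\lesssim\|\nabla_xu_\alpha\|_{L^2}\cdot\varepsilon\|\varphi\|_{H^k}.$$
Thus, for a large constant $C_0$, the quantity
$$\mathsf W=\sum_{|\alpha|\le k}\Big(\mathsf e_\alpha-16\pi\int u_\alpha^{00}\sigma_\alpha\,dx\Big)+C_0\,\varepsilon^2\|\varphi\|_{H^k}^2$$
is comparable to $W^2$, uniformly in $\varepsilon$. Together with (5.6), we have shown that $\frac d{dt}\mathsf W\lesssim\mathsf W+\varepsilon^{2N}$. Gronwall's inequality concludes the proof. ∎

### 5.3 Completing the proof of Theorem 5.1

For fixed $\varepsilon$, the system $\mathcal E=\mathcal V=0$ is a quasilinear wave system coupled to a transport equation. We use its classical local theory [6, 24]. Smooth data with $W$ finite launch a unique smooth solution. The solution continues while $W$ with $k=10$ is bounded, $h'$ is small, and $f'$ is supported in a fixed compact set on which $V$ is uniformly timelike.

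Take the data of Lemma 5.2. Proposition 5.3 with $k=10$ improves its own hypothesis, so by continuity the solution exists on $[0,T]$ for small $\varepsilon$. The same argument gives $W=O(\varepsilon^\infty)$ for each $k$. Sobolev's inequality and the equations then bound all derivatives of $u$ and $\varphi$.

By Lemma 2.1, the gauge field $\Upsilon$ of $h'$ solves a homogeneous linear wave equation. Its Cauchy data vanish by Lemma 5.2. Thus $\Upsilon=0$, and (1.2)–(1.3) hold. Finally $f'\ge0$, since it solves a continuity equation with nonnegative data. ∎

*Proof of Theorem 1.1(i)–(ii) and Theorem 1.2.* Apply Theorem 5.1 to the formal solutions of Propositions 4.1 and 4.2. The exact solutions inherit their expansions at $\mathbf{nf}$ and $\mathbf{wf}$. Only the energy identity of Theorem 1.2 remains.

With $\varphi$ as in (1.6),
$$\mathsf E(f_\varepsilon)-\mathsf E(\tilde f_\varepsilon)=\varepsilon^5\int\big(\tfrac12|v|^2-U\big)\varphi+O(\varepsilon^{6-}).$$
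Differentiate the integral using (1.6). The terms containing $U_\varphi$ and $\partial_tU$ cancel, by the continuity equation for $f_N$ and the symmetry of the Newtonian kernel. What is left is
$$-\int f_N\,v\cdot\nabla\Phi=-\tfrac15\,Q^{(5)}\cdot\dot Q.$$
The identity $Q^{(5)}\cdot\dot Q=|\dddot Q|^2+\frac d{dt}(Q^{(4)}\cdot\dot Q-\dddot Q\cdot\ddot Q)$ finishes the proof. ∎

## 6. The loss of mass

We now prove Theorem 1.1(iii). The effect has size $\varepsilon^{10}$, while (1.5) describes the metric only through order $\varepsilon^5$. This is enough, because the variation of the Hawking mass is quadratic in the deviation from spherical symmetry.

### 6.1 The variation of the Hawking mass

Let $S$ be a spacelike sphere with area $4\pi\mathsf r^2$ and Gauss curvature $K$. Let $L,\underline L$ be future null normals with $g(L,\underline L)=-2$. Denote the null second fundamental forms by $\chi,\underline\chi$, their traces by $\theta,\underline\theta$, their tracefree parts by $\hat\chi,\underline{\hat\chi}$, and the torsion by $\zeta$. The Hawking mass is
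$$m_H=\frac{\mathsf r}2\Big(1+\frac1{16\pi}\int_S\theta\underline\theta\Big).$$

Suppose that $S$ moves with normal velocity $\alpha(L+\underline L)$, where $\alpha>0$. Put
$$\eta=d\log\alpha+\zeta,\qquad \underline\eta=d\log\alpha-\zeta,\qquad \underline\mu=K+\tfrac14\theta\underline\theta-\operatorname{div}\underline\eta.$$
A bar over a quantity denotes its average over $S$.

**Lemma 6.1.** *In vacuum,*
$$\dot m_H=\frac{\mathsf r}{32\pi}\int_S\Big[-\alpha\underline\theta|\hat\chi|^2+2\alpha\theta|\underline\eta|^2-2\big(\alpha\theta-\overline{\alpha\theta}\big)\big(\underline\mu-\overline{\underline\mu}\big)\Big]+(\text{conjugate}), \tag{6.1}$$
*where the conjugate expression is obtained by exchanging $L$ and $\underline L$.*

*Proof.* We use the vacuum null structure equations [15, Chapter 1]. Along $\alpha L$, the area element varies at the rate $\alpha\theta$, and $\theta\underline\theta$ varies by
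$$\alpha\Big[-\underline\theta\big(\tfrac12\theta^2+|\hat\chi|^2\big)+\theta\big(2\operatorname{div}\underline\eta+2|\underline\eta|^2-2K-\theta\underline\theta\big)\Big].$$
Hence $\int\theta\underline\theta$ varies by $\int\alpha\big(-\underline\theta|\hat\chi|^2+2\theta|\underline\eta|^2-2\theta\underline\mu\big)$, and $\mathsf r$ varies by $\frac12\mathsf r\,\overline{\alpha\theta}$.

By the Gauss–Bonnet theorem, $m_H=\frac{\mathsf r}{8\pi}\int\underline\mu$. Combining these facts gives the displayed integral. The variation along $\alpha\underline L$ is its conjugate. ∎

### 6.2 Completing the proof of Theorem 1.1

Apply Lemma 6.1 to the coordinate spheres of fixed radius $r$, moving with $\partial_t$. For small $\varepsilon$ they lie in the vacuum region.

By (1.5), near these spheres
$$g_\varepsilon=g_{\rm sph}+\varepsilon^5\gamma+O(\varepsilon^{6-}).$$
Here $g_{\rm sph}=\mathring g+O(\varepsilon^3)$ is spherically symmetric, and $\gamma=h_Q-\frac12(\operatorname{tr}h_Q)\mathring g$, with indices lowered by $\mathring g$.

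Every term of (6.1) contains two factors that vanish in spherical symmetry. Each such factor equals $\varepsilon^5$ times its linearization at $\mathring g$ in the direction $\gamma$, up to $O(\varepsilon^{6-})$. Consequently $\partial_tm_H$ is $\varepsilon^{10}$ times a quadratic expression in $\gamma$, up to $O(\varepsilon^{11-})$.

We evaluate this expression for large $r$. In Minkowski space,
$$L=\partial_t+\partial_r,\qquad \underline L=\partial_t-\partial_r,\qquad \alpha=\tfrac12,\qquad \theta=-\underline\theta=\frac2r.$$
Write $s=t-r$ for retarded time. By (1.4), $h_Q=r^{-1}H(s,\omega)+O(r^{-2})$, where
$$H^{ij}=2\ddot I^{ij},\qquad H^{0i}=2\ddot I^{ij}\omega_j,\qquad H^{00}=2\ddot I^{ij}\omega_i\omega_j.$$
Each derivative along $L$ or along the sphere gains a factor $r^{-1}$, and $H(L,\cdot)=0$. In an orthonormal frame $e_A$ on the sphere, it follows that
$$\gamma_{AB}=\frac2r\,\ddot Q^{TT}_{AB}+O(r^{-2}),\qquad \gamma_{LA}=O(r^{-2}).$$
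Here $TT$ denotes the tracefree part of the restriction to the sphere.

Let a prime denote linearization. The formula for the linearized Christoffel symbols gives
$$\chi'_{AB}=\tfrac12L\gamma_{AB}+O(r^{-2}),\qquad \underline\chi'_{AB}=\tfrac12\underline L\gamma_{AB}+O(r^{-2}),\qquad \zeta'_A=-\tfrac14\underline L\gamma_{LA}+O(r^{-2}).$$
We also have $\alpha'=O(r^{-1})$ and $K'=O(r^{-3})$. Therefore
$$\underline{\hat\chi}'=\frac2r\,\dddot Q^{TT}+O(r^{-2}).$$
The linearizations of $\hat\chi$, $\eta$, $\underline\eta$, $\alpha\theta$ and $\alpha\underline\theta$ are $O(r^{-2})$. Those of $\underline\mu$ and its conjugate are $O(r^{-3})$.

All terms of (6.1) thus contribute $O(r^{-2})$, except the one containing $|\underline{\hat\chi}|^2$. That term contributes
$$-\frac1{8\pi}\int_{S^2}|\dddot Q^{TT}(t-r)|^2\,d\omega+O(r^{-1}).$$
For a tracefree symmetric matrix $X$,
$$|X^{TT}|^2=|X|^2-2|X\omega|^2+\tfrac12(\omega\cdot X\omega)^2.$$
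The spherical average of this is $\big(1-\frac23+\frac1{15}\big)|X|^2=\frac25|X|^2$. The coefficient of $\varepsilon^{10}$ in $\partial_tm_H$ is therefore
$$-\tfrac15|\dddot Q(t-r)|^2+O(r^{-1}).$$
The remainder depends only on $\Lambda$ and on finitely many derivatives of $I$ at $t-r$. This proves (iii). ∎
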